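\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Self-similar singularities of the porous medium equation]{The radial focusing solution is the least regular \\ self-similar solution of the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pressure of every nonzero backward self-similar solution of the porous medium equation $u_t=\Delta u^m$ vanishes at the focusing point to at least the order of the radial solution of Aronson and Graveleau, and that only the radial solution attains this order. This holds for all $m>1$ and in all dimensions $n\ge 2$, with no assumption of symmetry or on the shape of the hole. We deduce the sharp lower bound for the vanishing order of an arbitrary solution at any point where it has a limiting profile.
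\end{abstract}

\maketitle

\section{Introduction}

We study how much regularity a solution of the porous medium equation can lose when a hole in its support closes. The radial solution of Aronson-Graveleau \cite{AG} is the standard example of this loss, and is the natural candidate for the worst case. Our main result, Theorem \ref{main} below, shows that it is the unique worst case among all self-similar solutions.

Fix $m>1$ and $n\ge 2$. By a \emph{solution} of
\begin{equation} \label{PME}
u_t=\Delta (u^m)
\end{equation}
we mean a nonnegative continuous function satisfying (\ref{PME}) in the sense of distributions. Where $u>0$, the \emph{pressure} $v=\frac{m}{m-1}u^{m-1}$ solves
\begin{equation} \label{PME2}
v_t=(m-1)v\Delta v+|\nabla v|^2.
\end{equation}

For regular nondegenerate initial data the pressure is smooth up to the free boundary for a short time, by Daskalopoulos-Hamilton \cite{DH} and Koch \cite{Koch}. Chau-Weinkove \cite{CW} proved smoothness up to the initial time when $m\le 2$. For compactly supported data, smoothness returns at large times \cite{CVW, Koch, KKV}. Recently Liu-Wang-Zhou \cite{LWZ} proved it, outside the initial support, wherever the solution is monotone in a cone of directions.

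At intermediate times singularities can form. The pressure is always H\"older continuous, by Caffarelli-Friedman \cite{CF}, and in dimension one it is Lipschitz \cite{A}. For $n\ge 2$, finding the best H\"older exponent is a long-standing problem, and this exponent enters as an unknown parameter in sharp estimates such as those of \cite{AMU}. See \cite{V} for background and \cite{GST, GS, PS} for other results in the direction of optimal regularity.

We now describe the singularities that we consider. Let $0<\sigma<2$ and put $\al=2-\sigma$. A solution on $\R^n\times(-\infty,0]$ is \emph{self-similar of degree $\sigma$} if
\begin{equation} \label{ss}
v(\lambda x,\lambda^{\al}t)=\lambda^{\sigma}v(x,t), \quad \textrm{for all } \lambda>0.
\end{equation}
The relation $\al=2-\sigma$ is dictated by (\ref{PME2}), but no conservation law fixes $\sigma$. At the final time $v(x,0)=|x|^{\sigma}v(x/|x|,0)$, so a smaller degree means a worse singularity.

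Aronson-Graveleau \cite{AG} (see also \cite{AA1} and \cite[Section 4]{CW2}) proved that there is a number $\sigma_*=\sigma_*(m,n)\in(0,1)$ and a family of radial self-similar solutions of degree $\sigma_*$, with pressures
\begin{equation} \label{Grav}
|x|^{\sigma_*}\, c\,\psi\big(ct/|x|^{\al_*}\big), \qquad c>0, \quad \al_*=2-\sigma_*.
\end{equation}
The profile $\psi$ is continuous, vanishes on $(-\infty,-1]$, is positive on $(-1,0]$ and is $C^1$ on $[-1,0]$. Darcy's law $v_t=|\nabla v|^2$ at the free boundary reads $\psi'(-1)=\al_*^{-2}$. We call these the \emph{Graveleau solutions}. The exponent $\sigma_*$ comes from a connection problem for an ODE, and no formula for it is known.

Angenent-Aronson \cite{AA1} showed that these solutions describe the closing of radial holes. They later found that the Graveleau solutions undergo infinitely many symmetry breaking bifurcations as $m$ decreases to $1$ \cite{AA2}. The resulting nonradial self-similar solutions have their own degrees, which were computed numerically for rounded polygonal holes in \cite{BAA}. This leads to the following.

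\begin{question} \label{question}
Can a solution without radial symmetry be less regular than the Graveleau solutions?
\end{question}

For self-similar solutions we give a complete answer.

\begin{theorem} \label{main}
Let $m>1$ and $n\ge 2$, and let $u\not\equiv 0$ be a self-similar solution of degree $\sigma$. Then
$$\sigma\ge\sigma_*(m,n),$$
and equality holds if and only if $u$ is one of the Graveleau solutions \eqref{Grav}.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item[(i)] Nothing is assumed about the hole $\{u(\cdot,t)=0\}$. It may be unbounded, the origin may lie on its boundary, and we need neither convexity nor any regularity of the free boundary.
\item[(ii)] Suppose that the hole closes to a point, so that $u(x,0)>0$ for $x\neq 0$. Then $v(\cdot,0)$ is smooth away from the origin, and the theorem says that it is locally H\"older continuous with exponent $\sigma_*$. If $u$ is not radial, it is H\"older continuous with a strictly larger exponent.
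\item[(iii)] A bounded self-similar hole has diameter proportional to $|t|^{1/\al}$. The theorem gives $\al\le\al_*$, so it can be read as an isoperimetric inequality for the rate at which a hole closes.
\end{enumerate}
\end{remark}

Our second result concerns solutions which are not assumed to be self-similar. It applies whenever a solution approaches some limiting shape, under any normalization.

\begin{theorem} \label{second}
Let $u$ be a solution on $B_1\times(-1,0]$ with $u(0,0)=0$. Suppose that there is a positive function $\omega$, with $\ve^2/\omega(\ve)\to0$, such that the rescaled pressures
$$v^{\ve}(x,t)=\frac{1}{\omega(\ve)}\, v\Big(\ve x,\frac{\ve^2 t}{\omega(\ve)}\Big)$$
converge as $\ve\to0$, locally uniformly on $\R^n\times(-\infty,0]$, to a function $v^0\not\equiv0$. Then
$$\max_{|x|\le\ve}v(x,0)=\ve^{\sigma+o(1)} \quad \textrm{as } \ve\to 0,$$
for some $\sigma\ge\sigma_*$. Moreover, $\sigma>\sigma_*$ unless $v^0$ is of the form \eqref{Grav}.
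\end{theorem}

\begin{remark} \label{remark2} \
\begin{enumerate}
\item[(i)] The upper bound $\ve^{\sigma_*+o(1)}$ does not require a unique limit. It is enough that every sequence $\ve_j\to0$ has a subsequence along which $v^{\ve_j}$ converges locally uniformly to the pressure of a nonzero self-similar solution.
\item[(ii)] We do not prove that $\sigma_*$ is the best H\"older exponent for \emph{all} solutions. Our results say nothing about points where the rescaled solution keeps changing shape, for instance periodically in $\log \ve$.
\end{enumerate}
\end{remark}

We briefly explain the proof of Theorem \ref{main}. Focusing solutions of different degrees cross each other, so the comparison principle does not apply directly. For radial solutions one can count intersections, but this tool is lost without symmetry. We pass instead to the time integral $w$ of $u^m$. This is the Baiocchi transform, and it solves the dual equation $w_t=(\Delta w)^m$ (cf.\ \cite{BHV}). We compare $w$ with a radial solution $W$ of the same degree through the quantity
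$$Q=\frac{\partial}{\partial t}\Big(\frac{w-W}{\Phi}\Big).$$
Here $\Phi$ is the radial factor of a neutral mode of the equation linearized at $W$. It is the kind of mode responsible for the bifurcations in \cite{AA2}, except that we do not require its angular frequency to be an integer. The key point is that, with this choice of $\Phi$, the nonlinear terms in the equation for $Q$ have a good sign however far $w$ is from $W$. A sliding argument then gives the theorem.

The paper is organized as follows. Section \ref{sectionpotential} introduces the potential $w$. In Section \ref{sectionradial} we construct $W$, and in Section \ref{sectionlinear} we construct $\Phi$ and prove the two monotonicity properties which produce the good sign. Theorems \ref{main} and \ref{second} are proved in Sections \ref{sectionmain} and \ref{sectionlast}.

\section{Transformation to an equation for the potential} \label{sectionpotential}

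Throughout the paper we write $r=|x|$ and
$$\mu=\frac{m-1}{m},\qquad \nu=\frac1{m-1},\qquad p=1+\frac1\mu,\qquad \beta=2+\nu\sigma.$$
Thus $u^m=(\mu v)^{1/\mu}$, $1+\nu=m\nu=1/\mu$ and $\beta-\al=\sigma/\mu$. A function $f$ is \emph{homogeneous of degree $j$} if $f(\lambda x,\lambda^\al t)=\lambda^jf(x,t)$ for all $\lambda>0$. Where such an $f$ is differentiable, it satisfies
\begin{equation} \label{euler}
rf_r+\al tf_t=jf.
\end{equation}

We use three standard facts, for which see also \cite{V}.
\begin{enumerate}
\item[(1)] A solution is smooth on $\{u>0\}$, up to and including the final time.
\item[(2)] (Aronson-B\'enilan \cite{AB}) A solution on $\R^n\times[-T,0]$ satisfies $\Delta v\ge -C(m,n)/(t+T)$ in the sense of distributions. No growth condition is needed, by the existence and uniqueness theory of \cite{BCP, DK}.
\item[(3)] (Aronson-Caffarelli \cite{AC}) A solution on $\R^n\times[-T,0]$ satisfies, for all $R>0$,
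$$\int_{B_R}u(x,-T)\,dx\le C(m,n)\Big(R^{n+2\nu}\,T^{-\nu}+T^{n/2}\,u(0,0)^{1+n(m-1)/2}\Big).$$
\end{enumerate}
Letting $T\to\infty$ in (2) and using (\ref{PME2}), any solution on $\R^n\times(-\infty,0]$ satisfies
\begin{equation} \label{AB}
v_t\ge|\nabla v|^2, \quad \textrm{on } \{u>0\}.
\end{equation}
In particular it is nondecreasing in $t$.

\begin{lemma} \label{lemmapotential}
Let $u$ be a self-similar solution of degree $\sigma$. Then
\begin{equation} \label{universal}
u(x,t)\le C(m,n)\,(r^2/|t|)^{\nu}, \quad \textrm{for } t<0.
\end{equation}
The potential
$$w(x,t)=\int_{-\infty}^t u^m(x,\tau)\,d\tau$$
is continuous, nonnegative and homogeneous of degree $\beta$. It is smooth on $\{u>0\}$ and satisfies
\begin{equation} \label{dual}
w_t=u^m,\qquad \Delta w=u,
\end{equation}
and
\begin{equation} \label{front}
p\,r^2 w\ge \al^2t^2\,v\,u^m.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Delta u^m=u_t\ge0$, the function $u^m(\cdot,t)$ is subharmonic. The $L^{1/m}$ mean value inequality for nonnegative subharmonic functions bounds $\sup_{B_R}u(\cdot,t)$ by a constant times the average of $u(\cdot,t)$ over $B_{2R}$. We have $u(0,0)=0$ by (\ref{ss}), so (\ref{universal}) follows from fact (3).

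As $m\nu>1$, the integral defining $w$ converges locally uniformly. Integrating (\ref{PME}) in time gives $\Delta w=u$ in the sense of distributions for each $t\le 0$. If $u>0$ on a cylinder $B\times[t_1,t_2]$, then $w(\cdot,t_1)$ is smooth on $B$ by elliptic regularity. Hence $w=w(\cdot,t_1)+\int_{t_1}^tu^m$ is smooth on the cylinder.

For (\ref{front}), note that (\ref{euler}) gives $rv_r=\sigma v+\al|t|v_t\ge\al|t|v_t\ge0$ on $\{u>0\}$. Combined with (\ref{AB}), this gives $\al^2t^2v_t\le r^2$. Hence for $\tau\le t<0$, wherever $u(x,\tau)>0$,
$$\partial_\tau(vu^m)=p\,u^mv_\tau\le\frac{p\,r^2}{\al^2t^2}\,u^m.$$
We integrate in $\tau$, using that $vu^m\to0$ as $\tau\to-\infty$.
\end{proof}

\section{Constructing the radial solutions} \label{sectionradial}

In Sections \ref{sectionradial}, \ref{sectionlinear} and \ref{sectionmain} we assume that $0<\sigma\le\sigma_*$. Define
$$z=\log r-\frac1\al\log|t|,\qquad D=\{(x,t) \ | \ -r^\al<t\le0\}=\{0<z\le\infty\}.$$
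The set $D$ is connected, since $n\ge2$. Primes on functions of $z$ denote $z$ derivatives. On such functions we have $r\partial_r=\al|t|\partial_t=d/dz$.

Let $V$ be positive, radial and homogeneous of degree $\sigma$. Following the phase plane method of \cite{AG}, we consider the functions of $z$ given by
$$y=\frac{|t|V}{r^2},\qquad k=\frac{rV_r}{V}.$$
We have $|t|V_t/V=(k-\sigma)/\al$ and $r^2\Delta V/V=k'+k^2+(n-2)k$. So (\ref{PME2}) is equivalent to
\begin{equation} \label{system}
y'=(k-2)y,\qquad k'=\frac{\ell(k)}{y}-q(k),
\end{equation}
where
$$\ell(k)=\frac{\nu(k-\sigma)}{\al}=\nu\Big(1+\frac{k-2}{\al}\Big),\qquad q(k)=k\Big(\frac k\mu+n-2\Big).$$
We will use several times that
\begin{equation} \label{crit}
k''=\frac{\ell(k)(2-k)}{y}, \quad \textrm{wherever } k'=0.
\end{equation}

\begin{proposition} \label{propradial}
There is a smooth positive radial solution $U$ of \eqref{PME} on $D$, whose pressure $V$ is homogeneous of degree $\sigma$, such that $k'<0$ on $(0,\infty)$, $k>2$ for small $z$, and $k\to\sigma$ as $z\to\infty$. Moreover:
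\begin{enumerate}
\item[(i)] If $\sigma=\sigma_*$, then $U$ is the Graveleau solution with $c=1$, and $y/z\to1/\al$, $zk\to1$ as $z\to0$.
\item[(ii)] If $\sigma<\sigma_*$, then $(k,y)$ extends smoothly across $z=0$, and $\al ky>1$ at $z=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $\sigma=\sigma_*$. From (\ref{Grav}),
$$y=e^{-\al z}\psi(-e^{-\al z}),\qquad k=\sigma+\al e^{-\al z}(\psi'/\psi)(-e^{-\al z}).$$
This gives the stated limits, and $y\to0$ at both ends. We have $k\ge\sigma$ since $V_t\ge0$. In fact $k>\sigma$, because $k=\sigma$ would force $k'=-q(\sigma)<0$.

It remains to prove $k'<0$. Let $z_1\le z_2$ be the first and last points where $k=2$. At these points $k'\neq0$, since the orbit is not a rest point. By (\ref{crit}), a critical point of $k$ in $(0,z_1)$ would be a strict local maximum. As $k\to\infty$ at $0$, it would be preceded by a local minimum, which is impossible. Likewise, a critical point in $(z_2,\infty)$ would be a strict local minimum followed by a local maximum. So $k'<0$ on $(0,z_1]$ and on $[z_2,\infty)$. These two arcs are graphs $y=Y_1(k)$ over $[2,\infty)$ and $y=Y_2(k)$ over $(\sigma,2]$. By (\ref{system}), we also have $k'<0$ at all points of the phase plane above these graphs.

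Let $y$ attain its maximum at $\bar z$, so that $k(\bar z)=2$. Suppose $\bar z>z_1$. The orbit is not periodic, so $y(\bar z)>Y_1(2)$. Follow the orbit backwards from $\bar z$. While it lies above the graph of $Y_1$, the value of $k$ increases and $y$ solves the same first order ODE in $k$ as $Y_1$. By uniqueness it stays above this graph. Hence $k>2$ on $(0,\bar z)$, a contradiction. So $\bar z=z_1$. The same argument run forwards, with $Y_2$, gives $\bar z=z_2$. This proves (i).

Thus the Graveleau orbit is a smooth graph $y=Y_*(k)$ over $(\sigma_*,\infty)$. The derivative $dY_*/dk$ has the sign of $2-k$, and
\begin{equation} \label{Ystar}
Y_*(k)\to0 \ \textrm{ as } k\to\sigma_*,\qquad kY_*(k)\to1/\al_* \ \textrm{ as } k\to\infty.
\end{equation}

Now let $\sigma<\sigma_*$, and write $\ell_*$ for the function $\ell$ belonging to $\sigma_*$. Since $\al>\al_*$, the difference $\ell-\ell_*$ has the sign of $2-k$. Put $\Theta=y-Y_*(k)$. Along (\ref{system}), at a point where $\Theta=0$,
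$$\Theta'=-\frac{dY_*}{dk}\cdot\frac{\ell(k)-\ell_*(k)}{y}\le0.$$
So $\Theta'\le C|\Theta|$ on compact subsets of $\{k>\sigma_*,\ y>0\}$, and each of the inequalities $\Theta\le0$ and $\Theta<0$ is preserved as $z$ increases. By (\ref{Ystar}), an orbit with $\Theta\le0$ cannot reach $k=\sigma_*$ at a finite value of $z$.

Consider the orbits starting at $(k,y)=(2,y_0)$ with $y_0\ge Y_*(2)$. All of them have $k'<0$ initially. Let $I$ be the set of those $y_0$ for which the orbit reaches $k=\sigma$ at a finite value of $z$, with $k'<0$ up to that point. Since $k'=-q(\sigma)<0$ when $k=\sigma$, the set $I$ is relatively open. It contains all large $y_0$, because $y'\ge-2y$ and $q(k)\ge q(\sigma)>0$ while $\sigma\le k\le2$. It does not contain $Y_*(2)$, by the previous paragraph. So $y_1:=\inf I$ is not in $I$.

We claim that the forward orbit of $(2,y_1)$ satisfies $k>\sigma$ and $k'<0$ for all $z$. If not, consider the first point where one of these fails. If $k=\sigma$ there, then $y_1\in I$, which is false. Otherwise $k'=0$ and $\sigma<k<2$, and by (\ref{crit}) $k'$ becomes positive before $k$ reaches $\sigma$. The same is then true of nearby orbits, contradicting $y_1=\inf I$. This proves the claim.

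On this orbit $y$ decays exponentially, and $k'<0$ gives $0<\ell(k)<q(2)y$. So $k-\sigma$ decays exponentially too. But $k-\sigma$ is the logarithmic derivative of $V/r^\sigma=e^{\al z}y$. Hence $V$ extends to $t=0$, $x\neq0$, as a positive continuous function, and it is smooth there by fact (1).

Finally we follow the same orbit backwards from $(2,y_1)$. The inequality $\Theta\ge0$ is preserved as $z$ decreases, and while $k\ge2$ it gives
$$k'\le\frac{\ell_*(k)}{Y_*(k)}-q(k)<0,\qquad Y_*(k)\le y\le y_1.$$
So $k$ takes every value in $[2,\infty)$. Since $\al>\al_*$, (\ref{Ystar}) shows that $\al ky>1$ once $k$ is large. We translate $z$ so that such a point is $z=0$.
\end{proof}

Next we define a potential for $U$. Set $b=2\beta+n-2$ and $N=\beta(\beta+n-2)$.

\begin{lemma} \label{lemmaW}
There is a smooth radial function $W$ on $D$, homogeneous of degree $\beta$, with
$$W_t=U^m,\qquad \Delta W=U,\qquad NW\le r^2U,$$
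and $W>0$ at $t=0$. Its boundary values at $z=0$ are zero if $\sigma=\sigma_*$ and negative if $\sigma<\sigma_*$.
\end{lemma}

\begin{proof}
Write $X=r\partial_r$ and define $W$ by
\begin{equation} \label{Wdefn}
NW=r^2U+\al t\,(X+\beta+n-2)U^m=r^2U\Big(1-\al ky-\al\mu(\beta+n-2)y\Big).
\end{equation}
On radial functions we have the identity
\begin{equation} \label{identity}
r^2\Delta+(\beta-X)(X+\beta+n-2)=N.
\end{equation}
By (\ref{euler}), $\al(1+t\partial_t)=\beta-X$ on functions of degree $\beta-\al$. Differentiating (\ref{Wdefn}) in $t$ and using $U_t=\Delta U^m$ therefore gives $W_t=U^m$. Then $(\beta-X)W=\al tU^m$, and applying (\ref{identity}) to $W$ gives $\Delta W=U$. The remaining assertions follow from the last expression in (\ref{Wdefn}) and Proposition \ref{propradial}.
\end{proof}

Write $W=r^\beta F(z)$ and $U=r^{\beta-2}G(z)$. Then
\begin{equation} \label{FG}
F''+bF'+NF=G,\qquad F'=\al e^{-\al z}G^m>0,\qquad G'=\nu(k-\sigma)G,\qquad NF\le G.
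\end{equation}
The function $F$ has exactly one zero $z_0\in[0,\infty)$, and $z_0>0$ precisely when $\sigma<\sigma_*$. Define
$$A=\frac{\nu}{\al y}=\frac{G}{mF'},\qquad M=\frac{\ell(k)}{y}=\frac{\mu G'}{F'},\qquad d=2-k.$$
Then $A'=dA$, and $e^{-\al z}A$ has a positive limit at infinity. The first equation in (\ref{FG}) becomes
\begin{equation} \label{Feqn}
F''+(b-A)F'+NF=\mu G.
\end{equation}
If $\sigma=\sigma_*$, then Proposition \ref{propradial}, (\ref{FG}) and l'H\^opital's rule give
\begin{equation} \label{asymp1}
zA\to\nu,\qquad \frac{zG'}{G}\to\nu,\qquad \frac{zF''}{F'}\to\frac1\mu,\qquad \frac{F}{zF'}\to\frac1p, \qquad \textrm{as } z\to 0.
\end{equation}

\section{Solving the linearized equation} \label{sectionlinear}

We look for a constant $\Lambda$ and a positive function $\Phi=r^\beta\vp(z)$ with
\begin{equation} \label{Phieqn}
\Delta\Phi-\frac{\Phi_t}{mU^{m-1}}=\frac{\Lambda}{r^2}\Phi, \quad \textrm{on } D.
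\end{equation}
The left hand side is the linearization of $\Delta w-(w_t)^{1/m}$ at $W$. Writing $\kappa=N-\Lambda$, this is the ODE
\begin{equation} \label{phieqn}
\vp''+(b-A)\vp'+\kappa\vp=0.
\end{equation}
We use the weight $\rho=\exp\int_1^z(b-A)$, which tends to zero at infinity, and the notation
$$h=\frac{\vp'}{\vp},\qquad \eta=\frac{\vp'}{F'}=\frac{\Phi_t}{W_t}.$$

\begin{lemma} \label{lemmaphi}
There exist $\kappa>0$ and a solution $\vp$ of \eqref{phieqn}, continuous on $[0,\infty]$, with $\vp(0)=0$, $\vp(\infty)=1$ and $\vp'>0$ on $(0,\infty)$. The functions $\vp'$ and $\vp''$ are bounded at infinity, and $\rho\vp'$ has a finite positive limit at $0$. If $\sigma=\sigma_*$, then $zh\to1/\mu$ as $z\to0$.
\end{lemma}

\begin{proof}
Let $J(z)=\rho(z)^{-1}\int_z^\infty\rho$. For large $z$ the function $A$ is increasing, so $J\le1/(A-b)$. Also $J$ is bounded near $0$. This is clear if $\sigma<\sigma_*$, and if $\sigma=\sigma_*$ it holds because $\rho$ is decreasing near $0$. Hence $J$ is integrable on $(0,\infty)$.

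For $\kappa\ge0$ we solve the Volterra equation
$$\vp(z)=1-\kappa\int_z^\infty\frac{1}{\rho(\zeta)}\Big(\int_\zeta^\infty\rho\vp\Big)d\zeta$$
by iteration. The $j$th term of the series is bounded by $(\kappa\int_z^\infty J)^j/j!$. So we obtain a solution of (\ref{phieqn}) in $C([0,\infty])$ depending continuously on $\kappa$. It equals $1$ for $\kappa=0$, and for large $\kappa$ it has a zero in $[1,2]$ by Sturm's comparison theorem. Take the smallest $\kappa$ for which $\min\vp=0$. Then $0\le\vp\le1$ and
\begin{equation} \label{flux}
\rho\vp'=\kappa\int_z^\infty\rho\vp>0,
\end{equation}
so the zero of $\vp$ is at $z=0$. The bound $\vp'\le\kappa J$ and (\ref{phieqn}) give the assertions at infinity. This completes the proof if $\sigma<\sigma_*$.

If $\sigma=\sigma_*$, then $z\rho'/\rho\to-\nu$ by (\ref{asymp1}), so $\rho=z^{-\nu+o(1)}$ as $z\to0$. If $\vp=O(z^j)$ with $0\le j\le\nu-1$, then (\ref{flux}) gives $\vp'=O(z^j)$ and so $\vp=O(z^{j+1})$. Starting from $j=0$, we reach $\vp=O(z^j)$ for some $j>\nu-1$. Hence $\rho\vp$ is integrable, and $\rho\vp'$ has a finite limit $L>0$ at $0$. By l'H\^opital's rule $\vp/(z/\rho)\to L/(1+\nu)$, and so $zh\to1+\nu=1/\mu$.
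\end{proof}

The function $\Phi$ is positive and continuous on $D$. By (\ref{Phieqn}) and parabolic regularity, it is smooth on $D$, including at $t=0$. The next proposition is the source of the good sign in Section \ref{sectionmain}.

\begin{proposition} \label{propmono}
On $(0,\infty)$ we have $(Ah)'<0$ and $\eta'<0$.
\end{proposition}

\begin{proof}
We begin with $(Ah)'=A(h'+dh)$. Recall that $d'>0$, and let $\bar z>0$ be the zero of $d$. From (\ref{phieqn}) we have $h'=-h^2+(A-b)h-\kappa$, and differentiating,
\begin{equation} \label{hprime}
(\rho\vp^2h')'=\rho\vp^2Ahd.
\end{equation}
So $\rho\vp^2h'$ is decreasing on $(0,\bar z]$. Since $\vp(0)=0$, the positive function $h$ is unbounded near $0$, and so $h'<0$ at points arbitrarily close to $0$. Hence $h'<0$ on $(0,\bar z]$. It follows that $h\to\infty$ as $z\to0$, and that $(Ah)'<0$ on $(0,\bar z]$. On $[\bar z,\infty)$ we have $0\le d<2<b$, and (\ref{hprime}) gives
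$$\Big(\frac{\rho\vp^2}{A}(h'+dh)\Big)'=\frac{\rho\vp^2h}{A}\Big(d'+d(b+2h-d)\Big)>0.$$
The function being differentiated tends to zero at infinity, so it is negative. Thus $(Ah)'<0$ everywhere.

To prove $\eta'<0$ we need two claims. The first is that
\begin{equation} \label{claim1}
\Lambda\ge\mu N>q(\sigma).
\end{equation}
Indeed, by (\ref{Feqn}), (\ref{phieqn}) and $G\ge NF$,
$$\big(\rho(\vp'F-\vp F')\big)'=\rho\vp(\Lambda F-\mu G)\le(\Lambda-\mu N)\rho\vp F.$$
The function $\rho(\vp'F-\vp F')$ tends to zero at infinity. Its upper limit at $z_0$ is nonpositive, since $\rho\vp'$ is bounded and $F(z_0)=0$. So it cannot be strictly decreasing on $(z_0,\infty)$, and hence $\Lambda\ge\mu N$. The second inequality in (\ref{claim1}) holds because $q(\sigma)=\mu(\beta-\al)(\beta-\al+n-2)$.

The second claim is that
\begin{equation} \label{claim2}
M'<0, \quad \textrm{wherever } M>q(\sigma).
\end{equation}
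From (\ref{system}) we compute
$$M'=\frac{M}{k-\sigma}\big(M-\tilde q(k)\big),\qquad \textrm{where } \ \tilde q(k)=q(k)+(k-2)(k-\sigma).$$
Suppose that at some point $z_1$ we have $M_1:=M(z_1)>q(\sigma)$ and $M'(z_1)\ge0$. Then the convex function $\tilde q$ is at most $M_1$ at both ends of the interval $[\sigma,k(z_1)]$. As $k$ is decreasing, $\tilde q(k(z))\le M_1$ for all $z\ge z_1$. For such $z$,
$$(M-M_1)'\ge\frac{M}{k-\sigma}(M-M_1),$$
and so $M\ge M_1$. But $k'<0$ means that $M<q(k)$, and $q(k)\to q(\sigma)<M_1$. This contradiction proves (\ref{claim2}).

By the two claims, $\Lambda-M$ is positive for large $z$ and has at most one zero, where it changes sign from negative to positive. Differentiating (\ref{phieqn}) and (\ref{Feqn}) gives
$$\vp'''+(b-A)\vp''+(\kappa-A')\vp'=0,\qquad F'''+(b-A)F''+(N-A')F'=MF'.$$
Hence the function $Z=\rho(\vp''F'-\vp'F'')=\rho(F')^2\eta'$ satisfies
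$$Z'=\rho\vp'F'(\Lambda-M),$$
and $Z\to0$ at infinity. So $Z$ decreases on an initial interval, possibly empty, and then increases strictly to zero. It remains to check that $Z<0$ near $0$. By (\ref{FG}) and (\ref{phieqn}),
\begin{equation} \label{logeta}
\frac{\eta'}{\eta}=\frac{\vp''}{\vp'}-\frac{F''}{F'}=-(m-1)A-\frac{\kappa}{h}+\frac{NF}{F'}.
\end{equation}
If $\sigma<\sigma_*$, this is negative near $0$ because $F(0)<0$. If $\sigma=\sigma_*$, it is negative near $0$ by (\ref{asymp1}).
\end{proof}

We record the consequences that we need. Define
$$\theta_1=\big(\log(G/\vp)\big)',\qquad\theta_2=(\log\eta)'.$$
Since $G\eta/\vp=mAh$, Proposition \ref{propmono} says that
\begin{equation} \label{thetas}
\theta_2<0,\qquad\theta_1+\theta_2<0.
\end{equation}
If $\sigma=\sigma_*$, then (\ref{asymp1}), (\ref{logeta}) and Lemma \ref{lemmaphi} give
\begin{equation} \label{asymp2}
z\theta_1\to-1,\qquad z\theta_2\to-1, \qquad \textrm{as } z\to0.
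\end{equation}
Finally,
\begin{equation} \label{H}
H:=W_t-\frac{\Phi_t}{\Phi}W=U^m\Big(1-\frac{\eta F}{\vp}\Big)>0, \quad \textrm{on } D.
\end{equation}
This is clear for $z\le z_0$. For $z_0<z\le\infty$ it follows from $\vp(z)\ge\int_{z_0}^z\eta F'>\eta(z)F(z)$.

\section{Proof of Theorem \ref{main}} \label{sectionmain}

Let $u$ be a self-similar solution of degree $\sigma\le\sigma_*$, with potential $w$. For $0\le\delta\le1$, define continuous functions on $D$ by
$$\xi=\frac{w-(1+\delta)W}{\Phi},\qquad Q=\xi_t.$$
They are homogeneous of degrees $0$ and $-\al$. The parameter $\delta$ is needed only when $\sigma=\sigma_*$, to keep contact points away from the free boundary of $U$. Explicitly,
\begin{equation} \label{Qformula}
\Phi Q=u^m-\frac{\Phi_t}{\Phi}w-(1+\delta)H.
\end{equation}

We first show that $Q$ satisfies a strong maximum principle.

\begin{lemma} \label{keylemma}
Suppose that $Q\le0$ on $D$ and that $Q$ vanishes at some point of $D$.
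\begin{enumerate}
\item[(i)] If $\delta=0$, then $w=W$ on $D$.
\item[(ii)] If $\sigma=\sigma_*$, there are constants $z_*>0$ and $\delta_*\in(0,1]$, depending only on $m$ and $n$, such that if $\delta\le\delta_*$ then $Q$ vanishes at some point with $z_*\le z\le\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $s_0=\delta+\xi\eta$ and $s=s_0+\Phi Q/U^m$. Differentiating $w=(1+\delta)W+\xi\Phi$ in $t$ gives
$$u^m=(1+s)U^m.$$
Since $w\ge0$, we have $1+s_0\ge(1+\delta)H/U^m>0$ on $D$. In particular $u>0$ at every zero of $Q$. We now work on $D\cap\{u>0\}$, where all our functions are smooth.

Let
$$E(s)=1+\frac sm-(1+s)^{1/m}, \quad \textrm{for } s>-1.$$
This function is strictly convex, with minimum $E(0)=0$. We write $\dot E$ for its derivative. By (\ref{dual}),
$$(1+\delta)U+\xi\Delta\Phi+2\Phi_r\xi_r+\Phi\Delta\xi=\Delta w=u=U\Big(1+\frac sm-E(s)\Big).$$
By (\ref{Phieqn}), $\Delta\Phi=U\eta/m+\Lambda\Phi/r^2$. The terms $U\xi\eta/m$ cancel, leaving
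\begin{equation} \label{xieqn}
\Delta\xi+2\frac{\Phi_r}{\Phi}\xi_r+\frac{\Lambda}{r^2}\xi-\frac{Q}{mU^{m-1}}+\frac U\Phi\big(\mu\delta+E(s)\big)=0.
\end{equation}

We differentiate (\ref{xieqn}) with respect to $t$, and make three observations. First, the coefficient of $Q_t$ is
$$-\frac{1}{mU^{m-1}}+\frac{\dot E(s)}{U^{m-1}}=-\frac{1}{mu^{m-1}}.$$
Second, the term $2(\Phi_r/\Phi)_t\,\xi_r$ is a multiple of $Q$, because $r\xi_r=-\al tQ$ by (\ref{euler}). This is the essential use of self-similarity. Third, $E(s)-E(s_0)$ and $\dot E(s)-\dot E(s_0)$ are locally bounded multiples of $Q$. Since $\Lambda/r^2$ does not depend on $t$, we obtain
\begin{equation} \label{Qeqn}
\Delta Q+2\frac{\Phi_r}{\Phi}Q_r-\frac{Q_t}{mu^{m-1}}+fQ=-S,
\end{equation}
where $f$ is locally bounded and
$$S=\Big(\frac U\Phi\Big)_t\big(\mu\delta+E(s_0)\big)+\frac U\Phi\,\xi\eta_t\,\dot E(s_0).$$

By convexity, $\xi\eta\,\dot E(s_0)=(s_0-\delta)\dot E(s_0)\ge E(s_0)-E(\delta)$. As $\theta_2<0$, we have for $t<0$,
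\begin{equation} \label{Sbound}
\begin{split}
\frac{\al|t|\Phi}{U}\,S={}&\theta_1\big(\mu\delta+E(s_0)\big)+\theta_2\,\xi\eta\,\dot E(s_0)\\
\le{}&(\theta_1+\theta_2)E(s_0)+\mu\delta\,\theta_1-E(\delta)\,\theta_2.
\end{split}
\end{equation}
The first term on the last line is nonpositive by (\ref{thetas}). So if $\delta=0$, then $S\le0$ on all of $D$, using continuity at $t=0$. If $\sigma=\sigma_*$, then by (\ref{asymp2}) and $E(\delta)=O(\delta^2)$ there are $z_*,\delta_*>0$ such that $S\le0$ whenever $z<z_*$ and $\delta\le\delta_*$.

Suppose that $Q(x_0,t_0)=0$ and that $S\le0$ near $(x_0,t_0)$. We apply the strong maximum principle to (\ref{Qeqn}). No sign condition on $f$ is needed, since the maximum is zero. We find that $Q=0$ on a cylinder $B_\ve(x_0)\times(t_0-\ve,t_0]$. If $t_0=0$, this is a neighborhood of $(x_0,t_0)$ in $D$. If $t_0<0$, every point near $(x_0,t_0)$ is a dilate of a point of $B_\ve(x_0)\times\{t_0\}$, and $Q$ is homogeneous. In both cases $Q$ vanishes in a neighborhood of $(x_0,t_0)$ in $D$.

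For (i), the zero set of $Q$ is therefore open and closed in $D$, and so $Q\equiv0$. Then $u>0$ on $D$, and $S\equiv0$ by (\ref{Qeqn}). Now (\ref{Sbound}) and (\ref{thetas}) give $E(\xi\eta)=0$ for $t<0$. Hence $\xi\equiv0$.

For (ii), suppose that the zero set of $Q$ were contained in $\{z<z_*\}$. It would then be a nonempty proper subset of $D$ which is open and closed. This is impossible.
\end{proof}

Next we show that $Q$ is negative near $z=0$.

\begin{lemma} \label{lemmaboundary}
Suppose that either $\sigma<\sigma_*$ and $\delta=0$, or $\sigma=\sigma_*$ and $\delta>0$. Then there exists $z_\delta>0$, independent of $u$, such that $Q<0$ for $0<z\le z_\delta$.
\end{lemma}

\begin{proof}
By homogeneity we may take $r=1$, so that $t\to-1$ as $z\to0$. Recall that $\Phi_t/\Phi=h/(\al|t|)$ is positive and tends to infinity as $z\to0$.

If $\sigma<\sigma_*$, then $F(0)<0$ and so $H\to\infty$. Since $u^m$ is bounded by (\ref{universal}) and $w\ge0$, the result follows from (\ref{Qformula}).

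Let $\sigma=\sigma_*$. Put $a=\al|t|hv$, so that $v/V=a/(\al hy)$. By (\ref{front}),
$$u^m-\frac{\Phi_t}{\Phi}w\le u^m\Big(1-\frac ap\Big)=U^m(\al hy)^{-1/\mu}\,a^{1/\mu}\Big(1-\frac ap\Big)\le\frac{U^m}{p}(\mu\al hy)^{-1/\mu}.$$
For the last inequality we maximized over $a\ge0$, the maximum being at $a=1/\mu$. By Proposition \ref{propradial} and Lemma \ref{lemmaphi}, $\mu\al hy\to1$ as $z\to0$. On the other hand, by (\ref{asymp1}),
$$\frac{H}{U^m}=1-\frac{hF}{F'}\to1-\frac1{\mu p}=\frac1p.$$
Hence $\Phi Q\le U^m(-\delta/p+o(1))$ as $z\to0$, where the error term does not depend on $u$.
\end{proof}

We can now carry out the sliding argument.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\not\equiv0$ be self-similar of degree $\sigma\le\sigma_*$. We must show that $\sigma=\sigma_*$ and that $u$ is a Graveleau solution. For $c>0$, the function
$$u_c(x,t)=c^\nu u(x,ct)$$
is a self-similar solution of the same degree, with potential $w_c=c^\nu w(x,ct)$. Write $Q_{c,\delta}$ for the corresponding function $Q$. It is jointly continuous in $(x,t,c,\delta)$.

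For $\zeta>0$ let $K_\zeta$ be the compact set $\{r=1,\ \zeta\le z\le\infty\}\subset D$. By (\ref{Qformula}) and the monotonicity of $u$ in $t$,
$$\Phi Q_{c,\delta}\le c^{m\nu}\max_{|x|=1}u^m(x,0)-H, \quad \textrm{on } K_\zeta.$$
So by (\ref{H}) there is $c_0(\zeta)>0$, independent of $\delta$, such that
\begin{equation} \label{smallc}
Q_{c,\delta}<0 \ \textrm{ on } K_\zeta, \quad \textrm{for } c\le c_0(\zeta).
\end{equation}
As $u$ is nonzero, homogeneous and nondecreasing in $t$, there is a unit vector $x_1$ with $u(x_1,0)>0$. At $(x_1,0)$,
$$\Phi Q_{c,\delta}=c^\nu\Big(c\,u^m-\frac{\Phi_t}{\Phi}w\Big)-(1+\delta)H.$$
This is positive for $c\ge c_1$, where $c_1$ is independent of $\delta\in[0,1]$.

Let $\delta$ be as in Lemma \ref{lemmaboundary}, and define
$$c(\delta)=\inf\{c>0 \ | \ Q_{c,\delta}\ge0 \textrm{ at some point of } D\}\le c_1.$$
By Lemma \ref{lemmaboundary} and homogeneity, only points of $K_{z_\delta}$ are relevant here. Hence $c(\delta)>0$ by (\ref{smallc}). By compactness, $Q_{c(\delta),\delta}$ is nonpositive on $D$ and vanishes somewhere.

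Suppose first that $\sigma<\sigma_*$, and take $\delta=0$. Part (i) of Lemma \ref{keylemma} gives $Q_{c(0),0}\equiv0$, which contradicts Lemma \ref{lemmaboundary}.

Hence $\sigma=\sigma_*$. For $0<\delta\le\delta_*$, part (ii) of Lemma \ref{keylemma} shows that $Q_{c(\delta),\delta}$ has a zero in the fixed compact set $K_{z_*}$. In particular $c_0(z_*)\le c(\delta)\le c_1$. Let $\delta\to0$ along a sequence for which these zeros converge and $c(\delta)\to c>0$. Then $Q_{c,0}$ is nonpositive on $D$ and has a zero in $K_{z_*}$. By part (i) of Lemma \ref{keylemma} we have $w_c=W$, and so $u_c=U$, on $D$. In particular $u_c$ vanishes where $t=-r^\al$. Since it is nondecreasing in $t$, it vanishes outside $D$. Thus $u_c$ is the Graveleau solution with parameter $1$, and $u$ is the Graveleau solution with parameter $1/c$.
\end{proof}

\section{Proof of Theorem \ref{second}} \label{sectionlast}

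In this section we show that a limiting profile is automatically self-similar, and then apply Theorem \ref{main}.

Each $v^\ve$ is the pressure of a solution, and the domains of these solutions exhaust $\R^n\times(-\infty,0]$. So $v^0$ is the pressure of a solution on this set, with $v^0(0,0)=0$. By (\ref{AB}) it is nondecreasing in $t$. Hence $v^0(x_1,0)>0$ for some $x_1$.

For $\lambda>0$, put $\chi_\ve(\lambda)=\omega(\lambda\ve)/\omega(\ve)$. From the definition of $v^\ve$,
\begin{equation} \label{rescale}
v^\ve\big(\lambda x,\lambda^2t/\chi_\ve(\lambda)\big)=\chi_\ve(\lambda)\,v^{\lambda\ve}(x,t).
\end{equation}
Evaluating at $(x_1,0)$, we see that as $\ve\to0$,
$$\chi_\ve(\lambda)\to\chi(\lambda):=\frac{v^0(\lambda x_1,0)}{v^0(x_1,0)}.$$
The function $\chi$ is continuous and $\chi(1)=1$. It is multiplicative, because $\chi_\ve(\lambda_1\lambda_2)=\chi_{\lambda_2\ve}(\lambda_1)\chi_\ve(\lambda_2)$. Hence $\chi(\lambda)=\lambda^\sigma$ for some real $\sigma$, and $\sigma>0$ since $v^0(0,0)=0$. Letting $\ve\to0$ in (\ref{rescale}) gives
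$$v^0(\lambda x,\lambda^{2-\sigma}t)=\lambda^\sigma v^0(x,t).$$
If $\sigma\ge2$ then certainly $\sigma>\sigma_*$. Otherwise Theorem \ref{main} shows that $\sigma\ge\sigma_*$, with equality only if $v^0$ is of the form (\ref{Grav}).

Finally, let $\mathcal{M}(\ve)=\max_{|x|\le\ve}v(x,0)$. Then
$$\frac{\mathcal{M}(2\ve)}{\mathcal{M}(\ve)}=\frac{\max_{|x|\le2}v^\ve(x,0)}{\max_{|x|\le1}v^\ve(x,0)}\to2^\sigma, \quad \textrm{as } \ve\to0.$$
Since $\mathcal{M}$ is nondecreasing, it follows that $\mathcal{M}(\ve)=\ve^{\sigma+o(1)}$. This proves Theorem \ref{second}. Under the hypothesis of Remark \ref{remark2}, (i), the same formula gives $\liminf_{\ve\to0}\mathcal{M}(2\ve)/\mathcal{M}(\ve)\ge2^{\sigma_*}$, and hence the upper bound stated there. \qed

\end{document}
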